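\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=\arabic*),leftmargin=4ex}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Ad}{Ad}
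\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Comm}{Comm}

\title{Semifinite traces on algebras with a large symmetry group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study continuous actions of two kinds of groups on arbitrary von Neumann algebras: the unitary groups of infinite-dimensional real, complex and quaternionic Hilbert spaces, and the oligomorphic permutation groups. We show that an action of the first kind is, in a unique way, a state-preserving action twisted by a unitary representation lying inside the algebra. An action of the second kind has a system of imprimitivity whose blocks carry invariant states. This gives a general reason why semifinite harmonic functions on branching graphs are built from a finite part and a flange. We deduce a classification of the semifinite characters and stable factor representations of a wide class of infinite-dimensional groups in terms of finite characters. We also prove that $GL(\infty,\F_q)$ has no infinite characters.
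\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Traces on an AF-algebra are encoded by harmonic functions on its Bratteli diagram. The indecomposable \emph{finite} harmonic functions correspond to factor representations of finite type. The indecomposable \emph{semifinite} ones, which take the value $+\infty$ at some vertices, correspond to traceable factor representations of types I$_\infty$ and II$_\infty$, see \cite{Saf21a}.

Semifinite harmonic functions have been classified one graph at a time. Vershik and Kerov \cite{VK85} and Wassermann \cite{Was81} treated the Young graph. Boyer \cite{Boy83,Boy87,Boy92} worked on the graphs of the classical groups. Safonkin \cite{Saf21b} treated the zigzag graph, whose finite harmonic functions were found by Gnedin and Olshanski \cite{GO06}. The answers have a common shape: a semifinite function is made of a finite one and a finite combinatorial object, called a \emph{flange}. Wassermann's method detects the flange in a list of all primitive ideals. It needs that list, and it does not say why a flange should exist.

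In the present paper we show that the flange is forced by symmetry. Let a group $G$ act continuously, by automorphisms $\al_g$, on a von Neumann algebra $M$ with separable predual. Nothing else is assumed about $M$; it may be of type III.

The main result is Theorem \ref{thm:split}, where $G$ is the unitary group of a real, complex or quaternionic Hilbert space. It says that there is a unique continuous representation $u\colon G\to U(M)$ with $\al_h(u_g)=u_{hgh^{-1}}$ such that the action $\Ad u_g^*\circ\al_g$ preserves a faithful normal state. In particular, an ergodic action splits as $M=B(K)\otimes N$, where $K$ is an irreducible tensor representation of $G$ and the action on $N$ preserves a state. Here the flange is $K$. Theorem \ref{thm:impr} is the counterpart for oligomorphic groups, such as $\Sym(\N)$ or $\Aut(\Q,<)$. It says that the unit of $M$ is a sum of projections permuted by $G$, each of which supports a state invariant under its stabilizer. Here the flange is a finite set of marked points. In both cases the action has an invariant faithful normal semifinite weight.

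These theorems reduce invariant semifinite traces to finite data, with no knowledge of primitive ideals and no ring structure on $K_0$. They apply to the zigzag graph, to wreath products by arbitrary countable groups, and to $GL(\infty,R)$ for any countable ring $R$, see Examples \ref{ex:zig} and \ref{ex:groups}. For $O(\infty)$, $U(\infty)$, $Sp(\infty)$ and for every countable dense normal subgroup of an oligomorphic group, Theorem \ref{thm:char} classifies the indecomposable semifinite characters in terms of finite ones. It also classifies the wider class of \emph{stable} factor representations. That class was introduced by Vershik and Nessonov, who described it for $S(\infty)$ \cite{VN15}; see \cite{Nes24,DN25} for the hyperoctahedral group and the symmetric inverse semigroup. Finally, Proposition \ref{prop:GL} shows that every character of $GL(\infty,\F_q)$ is finite.

For commutative $M$, Theorem \ref{thm:impr} is due to Tsankov \cite{Tsa24}, who extended a theorem of Nessonov \cite{Nes18} on $\Sym(\N)$. Our proof is Tsankov's argument carried out in the standard form of $M$. That argument is not available for the unitary groups, which have no proper open subgroups. For them we use Olshanski's semigroup of contractions; for actions on measure spaces, semigroup extensions were developed by Neretin, see \cite{Ner23}. The new point is that the supports of partially invariant states generate a rigid subalgebra of $M$ (Lemma \ref{lem:key}), inside which $u$ can be constructed.

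We claim no priority for the description of the semifinite characters of $S(\infty)$ and of the classical groups, which are the subject of the papers cited above. Note also that our results reduce semifinite objects to finite ones and do not classify the latter.

\subsection{Organization of the paper}
In Section \ref{sec:groups} we recall the two classes of groups and their representations. Section \ref{sec:actions} collects general facts on actions and traces. Oligomorphic groups are treated in Section \ref{sec:olig} and the unitary groups in Section \ref{sec:class}. Section \ref{sec:char} is devoted to characters and harmonic functions.

\section{Oligomorphic and classical groups}\label{sec:groups}

\subsection{Oligomorphic groups}
A closed subgroup $G$ of $\Sym(\N)$ is \emph{oligomorphic} if it has finitely many orbits on $\N^k$ for every $k$. For open subgroups $A,B$ of such a group, the set $A\backslash G/B$ is finite.

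We write $A\preceq B$ if $A\cap B$ has finite index in $A$. We call $A$ and $B$ \emph{commensurable} if $A\preceq B\preceq A$. The group $\Comm(A)$ consists of those $g$ for which $gAg^{-1}$ is commensurable with $A$. A subgroup $V$ is \emph{self-commensurating} if $\Comm(V)=V$.

\begin{theorem}[{\cite[Theorem 4.2]{Tsa12}, \cite[Section 2]{Tsa24}}]\label{thm:tsankov}
Let $G$ be oligomorphic.
\begin{enumerate}
\item Every continuous unitary representation of $G$ is a direct sum of representations $\Ind_B^G\sigma$, where $B$ is open and $\sigma$ is trivial on an open subgroup of finite index in $B$.
\item In every sequence $A_1\preceq A_2\preceq\ldots$ of open subgroups, all terms from some point on are commensurable.
\end{enumerate}
\end{theorem}

\begin{observation}\label{obs:selfcomm}
Let $V$ be open and self-commensurating. If $V\preceq gVg^{-1}$, then $g\in V$; to see this, apply the second part of the theorem to the groups $g^nVg^{-n}$. Thus the coset $V$ is the only point of $G/V$ with a finite $V$-orbit.
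\end{observation}

\subsection{Classical groups}
Let $H$ be a separable infinite-dimensional Hilbert space over $\R$, $\C$ or $\mathbb H$ with a fixed orthonormal basis. By a \emph{classical group} we mean the group $G$ of all unitary operators on $H$ with the strong topology.

The letters $E,E',F$ denote finite-dimensional subspaces of $H$. We write $P_E$ for the projection onto $E$ and $G_E$ for the pointwise stabilizer of $E$. Let $E_n$ be the span of the first $n$ basis vectors and $G(n)$ its unitary group. The union $G(\infty)=\bigcup G(n)$ is $O(\infty)$, $U(\infty)$ or $Sp(\infty)$. Its representations are assumed to be continuous on each $G(n)$. A representation of $G(\infty)$ is \emph{tame} if the vectors fixed by $G(\infty)\cap G_{E_n}$ for some $n$ are dense.

\begin{theorem}[{Kirillov, Olshanski \cite{Ols78}; see also \cite{Nee13}}]\label{thm:KO}
A unitary representation of $G(\infty)$ extends to a continuous representation of $G$ if and only if it is tame. Every continuous unitary representation of $G$ is a direct sum of irreducible ones, and each of these embeds in a tensor power of $H\otimes_{\R}\C$.
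\end{theorem}

The group $G$ is weakly dense in the semigroup of all contractions of $H$. The map $T\mapsto T^{\otimes k}$ is weakly continuous on this semigroup. This gives the following.

\begin{observation}\label{obs:semigroup}
A continuous unitary representation $U$ of $G$ extends to a weakly continuous $*$-representation $T\mapsto U_T$ of the semigroup of contractions. For a scalar $t\in(0,1)$ the operator $U_t$ equals $t^k$ on the $k$-th tensor power, so it is positive and injective. A contraction of the form $1_E\oplus T'$ is a weak limit of elements of $G_E$. In particular, $U_{P_E}$ is the projection onto the $G_E$-fixed vectors. Since $U_0$ vanishes on the tensor powers of positive degree, finite-dimensional continuous representations of $G$, and of $G_E\cong G$, are trivial.
\end{observation}

\section{Actions on von Neumann algebras}\label{sec:actions}

Throughout the paper, $M$ is a von Neumann algebra with separable predual. By a trace on $M$ we mean a faithful normal semifinite trace. An action $\al$ of $G$ on $M$ is \emph{continuous} if $g\mapsto\psi\circ\al_g$ is norm continuous for every $\psi\in M_*$. For a subgroup $A$, the algebra of $A$-invariant elements is denoted by $M^A$. The action is \emph{ergodic} if $M^G=\C$.

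We use the following properties of the standard form $L^2(M)$, see \cite[Chapter IX]{Tak03}. The action is implemented by a canonical unitary representation $U$, which is continuous exactly when $\al$ is. The map $\psi\mapsto\psi^{1/2}$ is an equivariant bijection from $M_*^+$ onto the positive cone. Two vectors of the cone are orthogonal exactly when their supports are. Every self-adjoint vector is uniquely a difference of two orthogonal vectors of the cone. If $\al$ preserves a trace $\tau$, then $L^2(M)=L^2(M,\tau)$ and $U_g=\al_g$ on $M\cap L^2$.

\begin{definition}
For a subgroup $A\subset G$, let $z(A)$ be the supremum of the supports of all $A$-invariant normal states. If $z(A)\ne0$, then by separability it is the support of one such state. The action is called \emph{finite} if $z(G)=1$, that is, if it preserves a faithful normal state.
\end{definition}

\begin{lemma}\label{lem:z}
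\phantom{}
\begin{enumerate}
\item We have $\al_g(z(A))=z(gAg^{-1})$. If $B\subset A$, then $z(A)\le z(B)$, with equality if the index is finite.
\item The projection $z(A)$ commutes with $M^A$.
\item Every $A$-fixed vector of $L^2(M)$ lies in $z(A)L^2(M)z(A)$.
\item If $\al$ preserves a trace, then the $A$-invariant projections of finite trace form a directed family with supremum $z(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equality in the first part is obtained by averaging a state over $A/B$. For the second part, conjugate invariant states by unitaries of $M^A$. For the third part, write a fixed vector canonically as a linear combination of four vectors of the cone; these are fixed too. For the last part, take spectral projections of the densities of invariant states.
\end{proof}

By the third part and Theorems \ref{thm:tsankov} and \ref{thm:KO}, for a continuous action the projections $z(A)$ with $A$ open, respectively $z(G_{E_n})$, increase to $1$.

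\begin{remark}\label{rem:Cstar}
Let $G$ act on a separable $C^*$-algebra $\A$, continuously in norm on each element. Let $\tau$ be an invariant lower semicontinuous semifinite trace on $\A$. It extends to a trace on the von Neumann algebra $M$ generated by the associated representation \cite[Chapter 6]{Dix77}. The action extends to $M$, and the extension is continuous. Indeed, if $x$ lies in the ideal of definition of $\tau$, then $\langle U_gx,x\rangle=\tau(\al_g(x)x^*)$ is continuous in $g$, and such $x$ are dense in $L^2(M)$.
\end{remark}

\section{Actions of oligomorphic groups}\label{sec:olig}

In this section $\al$ is a continuous action of an oligomorphic group $G$ on $M$.

\begin{lemma}\label{lem:orth}
If $A,B$ are open and $z(A)z(B)\neq0$, then there is an open subgroup $C$ with $A\preceq C$, $B\preceq C$ and $z(C)\ne0$.
\end{lemma}

\begin{proof}
Take invariant states with supports $z(A)$ and $z(B)$. The corresponding vectors of the cone are not orthogonal. Decompose $L^2(M)$ by Theorem \ref{thm:tsankov}. The components of the two vectors in some summand $\Ind_{B'}^G\sigma$ are not orthogonal, so both are nonzero at some point $y\in G/B'$. The pointwise norm of a fixed vector is square summable and constant on orbits. Hence the orbits $Ay$ and $By$ are finite, that is, $A,B\preceq G_y$. The fibre at $y$ is fixed by an open subgroup $C$ of finite index in $G_y$. By Lemma \ref{lem:z}, $z(C)\neq0$.
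\end{proof}

\begin{theorem}\label{thm:impr}
There are a countable $G$-set $X$ with open self-commensurating stabilizers and nonzero projections $p_x\in M$, $x\in X$, such that
$$\sum_{x\in X}p_x=1,\qquad \al_g(p_x)=p_{gx},$$
and the action of $G_x$ on $p_xMp_x$ is finite for each $x$. For any such family and any open subgroup $A$,
\begin{equation}\label{eq:zA}
z(A)=\sum_{x\colon Ax\ \mathrm{is\ finite}}p_x.
\end{equation}
\end{theorem}

\begin{proof}
By the second part of Theorem \ref{thm:tsankov}, there is a $\preceq$-maximal open subgroup $A$ with $z(A)\ne0$. Put $p=z(A)$ and $V=\Comm(A)$. The group $V$ consists of finitely many double cosets of $A$, and each of them contains finitely many cosets. So $A$ has finite index in $V$. It follows that $V$ is self-commensurating and $p=z(V)$.

Suppose that $p\,\al_g(p)\neq0$. Lemma \ref{lem:orth} gives $C$ with $A,gAg^{-1}\preceq C$ and $z(C)\neq 0$. By maximality the three groups are commensurable, so $g\in V$. Thus the projections $\al_g(p)$, $gV\in G/V$, are pairwise orthogonal. Their sum $e$ is invariant, and the same argument applies to $(1-e)M(1-e)$ if $e\ne1$. A maximal orthogonal family of such orbits is therefore a partition of unity.

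Let us prove \eqref{eq:zA}. If $Ax$ is finite, then $p_x\le z(A\cap G_x)=z(A)$. If $Ax$ is infinite, then an $A$-invariant normal state takes equal values on infinitely many orthogonal projections, and so vanishes on $p_x$.
\end{proof}

\begin{corollary}\label{cor:olig}
The action preserves a faithful normal semifinite weight. If it preserves a trace $\tau$, then there is a partition of unity into projections $q_y$ of finite trace that are permuted by $G$. Thus $\tau$ is the sum of the bounded functionals $\tau(q_y\,\cdot\,q_y)$, which are permuted by $G$.
\end{corollary}

\begin{proof}
Choose one point $x$ in each orbit. For the first claim, take a $G_x$-invariant state with support $p_x$ and sum the distinct translates of all these states. For the second, split $p_x$ into $G_x$-invariant projections of finite trace by Lemma \ref{lem:z}, and translate them.
\end{proof}

\begin{example}\label{ex:zig}
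Let $\Omega$ be the compact space of all linear orders on the set $\Q$, and let $G=\Aut(\Q,<)$. An order on a finite set $S\subset\Q$ arranges $S$ into a word, whose ascents and descents form a zigzag $\la$. Given a semifinite harmonic function $\varphi$ on the zigzag graph, assign the mass $\varphi(\la)$ to the corresponding cylinder in $\Omega$. Inserting any new rational into the word in all possible places produces each upper neighbour of $\la$ once; this is the Pieri rule, see \cite{GO06}. Hence $\varphi$ defines an invariant semifinite trace on $C(\Omega)$, and Remark \ref{rem:Cstar} applies.

The open subgroups of $G$ are the pointwise stabilizers of finite sets. So Theorem \ref{thm:impr} attaches to almost every order a finite set of exceptional rationals. By \eqref{eq:zA}, on a cylinder of finite mass all of them belong to $S$. This is the analog of the fact that the finiteness ideal in \cite{Saf21b} consists of zigzags containing the whole flange. In this example $M$ is commutative, so the theorem of \cite{Tsa24} is enough.
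\end{example}

\begin{example}\label{ex:groups}
Let $\Ga\supset S(\infty)$ be a countable group such that conjugation by $S(\infty)$ extends to an action of $\Sym(\N)$ on $\Ga$ with open stabilizers. One can take the wreath product of any countable group with $S(\infty)$, the group $GL(\infty,R)$ over any countable ring, or $\bigcup_n\Aut(F_n)$. A lower semicontinuous trace on $C^*(\Ga)$ is invariant under $S(\infty)$, hence under its closure $\Sym(\N)$. By Remark \ref{rem:Cstar} and Corollary \ref{cor:olig}, every such semifinite trace is a sum of positive definite functions on $\Ga$ that are permuted by $\Sym(\N)$.
\end{example}

\section{Actions of classical groups}\label{sec:class}

In this section $\al$ is a continuous action of a classical group $G$ on $M$. We write $z_E=z(G_E)$ and denote by $D$ the von Neumann algebra generated by all the $z_E$. It is globally invariant under $\al$. In Sections \ref{sub:contr} and \ref{sub:D} we assume that $\al$ preserves a trace $\tau$.

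\subsection{The action of contractions}\label{sub:contr}

\begin{lemma}\label{lem:Phi}
For every contraction $T$ of $H$, the operator $U_T$ restricted to $M\cap L^2$ extends to a normal completely positive contraction $\Phi_T\colon M\to M$. These maps have the following properties.
\begin{enumerate}
\item $\Phi_{ST}=\Phi_S\Phi_T$, $\Phi_g=\al_g$ for $g\in G$, and $\tau(\Phi_T(x)y)=\tau(x\,\Phi_{T^*}(y))$ for $x\in M$, $y\in M\cap L^1$.
\item If $T$ is a weak limit of elements of a subgroup $A$, then $\Phi_T$ is an $M^A$-bimodule map.
\item $\Phi_{P_E}(1)=z_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $g_n\to T$ weakly. For $x\in M\cap L^2$ the sequence $\al_{g_n}(x)$ is bounded in $M$ and converges weakly in $L^2$ to $U_Tx$. So $U_Tx\in M$ and the convergence is $\sigma$-weak. If $x\in M\cap L^1$, then $\|U_Tx\|_1\le\|x\|_1$ by lower semicontinuity.

Define $\Phi_T$ as the adjoint of the contraction of $L^1$ given by $U_{T^*}$. It is normal and agrees with $U_T$ on the $\sigma$-weakly dense ideal $M\cap L^2$. Complete positivity and the first two properties hold on this ideal, hence on $M$.

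The map $\Phi_{P_E}$ sends $M\cap L^2$ to $G_E$-fixed vectors, so $\Phi_{P_E}(1)\le z_E$ by Lemma \ref{lem:z}. It fixes every $G_E$-invariant projection of finite trace, which gives the opposite inequality.
\end{proof}

For a scalar $t\in(0,1)$ put $k_t=\Phi_t(1)$. Since $t$ commutes with $G$, we have $k_t\in M^G$. By Lemma \ref{lem:z}, $k_t$ commutes with $D$. Moreover,
\begin{equation}\label{eq:kt}
\Phi_t(z_E)=\Phi_{P_E}(\Phi_t(1))=k_tz_E.
\end{equation}

The map $\Phi_t$ is faithful. Indeed, a nonzero positive element dominates a nonzero positive element of $M\cap L^2$, and $U_t$ is injective. The kernel projection $e$ of $k_t$ lies in $M^G$ and satisfies $\Phi_t(e)=k_te=0$. So $k_t$ is injective.

\begin{lemma}\label{lem:scalar}
For all $x\in D$ we have $\Phi_t(x)=k_tx$.
\end{lemma}

\begin{proof}
For $y\in M\cap L^2$, the Kadison--Schwarz inequality and \eqref{eq:kt} give
$$\Phi_t(z_Ey)\,\Phi_t(z_Ey)^*\le\|y\|^2\,\Phi_t(z_E)\le\|y\|^2z_E.$$
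So $U_t$ preserves the subspace $z_EL^2$. Being self-adjoint, it commutes with left multiplication by $z_E$, and hence by any $x\in D$. Thus $\Phi_t(xy)=x\Phi_t(y)$ for $y\in M\cap L^2$. By normality this holds for $y=1$.
\end{proof}

\subsection{The algebra $D$}\label{sub:D}

The next lemma is the main step of the proof.

\begin{lemma}\label{lem:key}
Every element of $z_EDz_E$ is $G_E$-invariant.
\end{lemma}

\begin{proof}
Fix $x\in z_EDz_E$ and $t\in(0,1)$. Factor the scalar $t$ as $RS=SR$, where
$$R=P_E+t(1-P_E),\qquad S=tP_E+(1-P_E).$$
Put $c=\Phi_R(x)$. The map $\Phi_R$ is an $M^{G_E}$-bimodule map, so $c=z_Ecz_E$. We have $\Phi_S(z_E)=\Phi_{tP_E}(1)=k_tz_E$, and $\Phi_S(c)=k_tx$ by Lemma \ref{lem:scalar}. Applying $\Phi_S$ to the positive matrix $(z_E,c)^*(z_E,c)$, we get
$$\begin{pmatrix}k_tz_E&k_tx\\ k_tx^*&\Phi_S(c^*c)\end{pmatrix}\ge0.$$
Multiply by the row $(-x^*,1)$ on the left and by its adjoint on the right. Using Lemma \ref{lem:scalar} again, we obtain
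$$\Phi_S(c^*c)\ge k_tx^*x=\Phi_S\Phi_R(x^*x).$$
The element $d=\Phi_R(x^*x)-c^*c$ is positive by the Kadison--Schwarz inequality, and we have just shown that $\Phi_S(d)\le0$. Hence $\Phi_t(d)=\Phi_R\Phi_S(d)=0$. As $\Phi_t$ is faithful, $d=0$.

Let $q$ be a $G_E$-invariant projection of finite trace. Then $U_R(xq)=cq$ and $\Phi_R(q)=q$, so
$$\|U_R(xq)\|_2^2=\tau(c^*c\,q)=\tau(\Phi_R(x^*x)\,q)=\tau(x^*x\,q)=\|xq\|_2^2.$$
The operator $U_R$ is a positive contraction, because $R$ is the square of a self-adjoint contraction. Therefore $U_R(xq)=xq$.

As $t\to0$ we have $R\to P_E$, so $U_{P_E}(xq)=xq$. This means that $\al_g(x)q=xq$ for all $g\in G_E$. It remains to let $q$ increase to $z_E$.
\end{proof}

\begin{lemma}\label{lem:central}
The central support of $z_E$ in $D$ depends only on $n=\dim E$. Denoting it by $c_n$, we have $c_n\uparrow1$.
\end{lemma}

\begin{proof}
Suppose that $P_E$ maps $E'$ bijectively onto $E$. For small $t$ there is a contraction $T$ with $P_EP_{E'}T=tP_E$. Then
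$$\Phi_{P_E}(z_{E'})=\Phi_{P_EP_{E'}}(1)\ge\Phi_{P_EP_{E'}}(\Phi_T(1))=k_tz_E.$$
By Lemma \ref{lem:key} the element $z_Ez_{E'}z_E$ lies in $M^{G_E}$. So Lemma \ref{lem:Phi} gives
$$z_Ez_{E'}z_E=\Phi_{P_E}(z_Ez_{E'}z_E)=z_E\,\Phi_{P_E}(z_{E'})\,z_E\ge k_tz_E.$$
Since $k_t$ is injective, a central projection of $D$ that annihilates $z_{E'}$ also annihilates $z_E$. Our assumption is symmetric in $E$ and $E'$, so the two central supports coincide.

Given any two subspaces of the same dimension, a generic third one projects bijectively onto both. This proves the first claim. The second follows from $z_{E_n}\uparrow1$.
\end{proof}

\begin{lemma}\label{lem:u}
There is a continuous representation $u\colon G\to U(D)$ such that
\begin{equation}\label{eq:u}
u_gxu_g^*=\al_g(x)\quad(x\in D,\ g\in G),\qquad u_gz_E=z_E\quad(g\in G_E).
\end{equation}
\end{lemma}

\begin{proof}
First let $g-1$ have finite rank, and denote its range by $F$. Then $g\in G_E$ if and only if $E\perp F$. For such $E$ we set
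$$u_g\Bigl(\sum_ix_i\xi_i\Bigr)=\sum_i\al_g(x_i)\xi_i,\qquad x_i\in D,\quad \xi_i\in z_EL^2.$$
By Lemma \ref{lem:key}, $z_E\al_g(y^*x)z_E=z_Ey^*xz_E$ for $x,y\in D$. So the formula preserves scalar products. By Lemma \ref{lem:central} it defines a unitary operator on $c_nL^2$, where $n=\dim E$. These operators are compatible as $E$ increases inside $F^\perp$, and together they give a unitary operator $u_g$ on $L^2$.

The formula shows that $u_g$ commutes with the commutant of $D$, so $u_g\in D$. It also shows that \eqref{eq:u} holds, that $u_{gh}=u_gu_h$, and that $u$ is continuous on each $G(n)$.

The subspace $z_{E_n}L^2$ is fixed by $G(\infty)\cap G_{E_n}$, and $z_{E_n}\uparrow1$. Thus $u$ is tame on $G(\infty)$, and by Theorem \ref{thm:KO} it extends to a continuous representation of $G$ in $D$. By continuity the extension satisfies the first identity in \eqref{eq:u}, and the second one for $E=E_n$. The case of arbitrary $E$ follows by conjugation.
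\end{proof}

\subsection{The splitting theorem}

We now drop the assumption that there is an invariant trace.

\begin{theorem}\label{thm:split}
Let $\al$ be a continuous action of a classical group $G$ on $M$. There is a unique continuous representation $u\colon G\to U(M)$ such that
\begin{enumerate}
\item $\al_h(u_g)=u_{hgh^{-1}}$ for all $g,h\in G$;
\item the action $\beta_g=\Ad u_g^*\circ\al_g$ is finite.
\end{enumerate}
Moreover, $u_{P_E}=z_E$ for every $E$.
\end{theorem}

The first condition guarantees that $\beta$ is an action and that it fixes $u(G)''$ pointwise.

\begin{proof}
\textit{Uniqueness.} Let $u$ satisfy both conditions, and put $p=u_{P_E}$. If $\psi$ is a faithful $\beta$-invariant normal state, then $\psi(p\,\cdot\,p)$ is invariant under $\al(G_E)$. Hence $p\le z_E$.

Conversely, by Theorem \ref{thm:KO} the algebra $u(G)''$ is a direct sum of algebras $B(K_i)$ with $K_i$ irreducible. The restriction of an $\al(G_E)$-invariant normal state to it is given by trace class operators that commute with $G_E$. Their eigenspaces with nonzero eigenvalues are finite-dimensional. By Observation \ref{obs:semigroup} they consist of $G_E$-fixed vectors. So the state vanishes on $1-p$, and $p=z_E$.

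It remains to check that products of finite rank projections are weakly dense in the semigroup of contractions. Let $J\colon E\to E'$ be an isometry onto a subspace $E'\perp E$. Let $Q_j$ be the projection onto $\{\cos\frac{\pi j}{2m}\,v+\sin\frac{\pi j}{2m}\,Jv\mid v\in E\}$. Then
$$Q_m\cdots Q_1Q_0=\bigl(\cos\tfrac{\pi}{2m}\bigr)^mJP_E\longrightarrow JP_E\qquad(m\to\infty).$$
For $g\in G$, the operator $gP_E$ is a product of two operators of the form $JP_E$: it suffices to pass through a subspace orthogonal to $E+gE$. Finally, $gP_{E_n}\to g$. Thus the projections $z_E$ determine $u$.

\textit{Existence when $\al$ preserves a trace.} Take $u$ from Lemma \ref{lem:u}. Since $u_g\in D$, the first condition follows from \eqref{eq:u}. The action $\beta$ is continuous, preserves the trace, and fixes $D$ pointwise. Let $z'_E$ and $\Phi'_T$ be the projections and the maps attached to $\beta$.

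By \eqref{eq:u}, $\beta_g=\al_g$ on $z_EMz_E$ for $g\in G_E$. Hence $z'_E\ge z_E$. By Lemma \ref{lem:z}, $z'_E$ commutes with $D$, so $z'_E\ge c_n$ for $n=\dim E$. Now take two orthogonal subspaces $E,E'$ of dimension $n$. As $P_EP_{E'}=0$, Lemma \ref{lem:Phi} gives
$$z'_{\{0\}}=\Phi'_{P_E}\Phi'_{P_{E'}}(1)=\Phi'_{P_E}(z'_{E'})\ge\Phi'_{P_E}(c_n)=c_nz'_E=c_n.$$
Letting $n\to\infty$, we obtain $z'_{\{0\}}=1$. So $\beta$ is finite.

\textit{Existence in general.} Fix a faithful normal state $\psi$ and let $\wt M=M\rtimes_{\sigma^\psi}\R$ be the core of $M$. It is generated by $M$ and a one-parameter group $\ell_s$. It carries a canonical trace and the dual action $\theta$, and $\wt M^{\theta}=M$ \cite[Chapter XII]{Tak03}. The action $\al$ has a canonical extension $\wt\al$, given by
$$\wt\al_g(\ell_s)=(D(\psi\circ\al_g^{-1}):D\psi)_s\,\ell_s.$$
This extension preserves the trace and commutes with $\theta$ \cite[Section 12]{HS90}.

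The action $\wt\al$ is continuous. Indeed, $g\mapsto\wt\al_g(x)$ is strongly continuous for the generators $x$, hence weakly Borel for all $x\in\wt M$. So the representation of $G$ on $L^2(\wt M)$ is Borel, and Borel homomorphisms of Polish groups are continuous.

By the previous step there is a representation $u$ in $\wt M$ with the required properties for $\wt\al$. The representation $\theta_s(u)$ has the same properties, so $\theta_s(u)=u$ by uniqueness. Thus $u$ takes values in $M$. A faithful normal state on $\wt M$ invariant under $\Ad u^*\circ\wt\al$ restricts to a faithful normal $\beta$-invariant state on $M$.
\end{proof}

\begin{corollary}\label{cor:class}
There is a partition of unity into invariant projections $e_i$ such that
$$e_iMe_i\cong B(K_i)\otimes N_i,\qquad \al=\Ad K_i\otimes\beta_i,$$
where $K_i$ is an irreducible continuous representation of $G$ and $\beta_i$ is a finite action on $N_i$. In particular, $\al$ preserves a faithful normal semifinite weight. If $\al$ preserves a trace $\tau$, one can choose the $e_i$ so that $\tau=\Tr\otimes\tau_i$ on $e_iMe_i$ with $\tau_i$ finite.
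\end{corollary}

\begin{proof}
The minimal central projections $e_i$ of $u(G)''$ are invariant, and $e_iu(G)''\cong B(K_i)$. Let $N_i$ be the relative commutant of this factor in $e_iMe_i$. Since $\beta$ fixes $B(K_i)$, we get the splitting. An invariant weight is $\sum_i\Tr\otimes\psi_i$, where $\psi_i$ is a faithful $\beta_i$-invariant normal state. For the last claim, split the unit of $N_i$ further into invariant projections of finite trace by Lemma \ref{lem:z}.
\end{proof}

\section{Semifinite characters and harmonic functions}\label{sec:char}

We consider pairs of groups $\Ga\subset G$ of two kinds.
\begin{itemize}
\item[(O)] $G$ is oligomorphic and $\Ga$ is a countable dense normal subgroup. By the Baire theorem the elements of $\Ga$ have open centralizers. Let $G_n$ be a decreasing basis of open subgroups of $G$, and let $\Ga_n$ be the centralizer of $G_n$ in $\Ga$.
\item[(C)] $G$ is classical and $\Ga=G(\infty)$. We put $G_n=G_{E_n}$ and $\Ga_n=G(n)$.
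\end{itemize}
Case (O) includes $S(\infty)$, its wreath products with finite groups, and $GL(\infty,\F_q)$.

In both cases $\Ga=\bigcup\Ga_n$, and $\Ga_n$ commutes with $G_n$. A representation of $\Ga$ is called tame if the vectors fixed by $\Ga\cap G_n$ for some $n$ are dense. Tame representations extend continuously to $G$. In case (C) this is Theorem \ref{thm:KO}, and in case (O) they are continuous in the topology of $G$.

Let $\A$ be $C^*(\Ga)$ in case (O). In case (C), let $\A$ be the Str\u{a}til\u{a}--Voiculescu algebra \cite{SV75}, which is generated by the algebras $C^*(G(n))$.

\begin{definition}
Let $\pi$ be a factor representation of $\Ga$ in a separable space, and let $M=\pi(\Ga)''$. We call $\pi$ \emph{stable} if $\Ad\pi$ extends to a continuous action of $G$ on $M$, cf.\ \cite{VN15}. We call $\pi$ \emph{traceable} if $M$ has a trace $\tau$ with $0<\tau(\pi(a))<\infty$ for some positive $a\in\A$. In this case $\tau\circ\pi$ is called an \emph{indecomposable character} of $\Ga$. It is \emph{finite} if $\tau(1)<\infty$, and \emph{semifinite} or \emph{infinite} otherwise.
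\end{definition}

A character determines $\pi$ up to quasi-equivalence \cite[Chapter 6]{Dix77}. If the groups $\Ga_n$ are compact, evaluate the character at minimal projections of their group algebras. This gives the corresponding indecomposable harmonic function on the branching graph of $\Ga$.

\begin{lemma}\label{lem:stable}
If $\pi$ is traceable, then some algebra $\pi(\Ga_n)''$ contains a nonzero projection of finite trace, and $\pi$ is stable.
\end{lemma}

\begin{proof}
Take $a$ as in the definition and $\varepsilon<\|\pi(a)\|/3$. For large $n$ there is a positive $b\in\pi(\Ga_n)''$ with $\|\pi(a)-b\|<\varepsilon$. The spectral projection $q=1_{(2\varepsilon,\infty)}(b)$ is nonzero. Its range meets the range of $1_{[0,\varepsilon]}(\pi(a))$ trivially. Hence $\tau(q)\le\tau(1_{(\varepsilon,\infty)}(\pi(a)))<\infty$.

As $M$ is a factor, the vectors $\pi(\ga)q\pi(\ga')$ span a dense subspace of $L^2(M)$. Each of them is fixed under conjugation by $\Ga\cap G_m$ for large $m$. So the conjugation representation is tame and extends to $G$. The operators of the extension normalize $M$ and define the required action.
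\end{proof}

We now introduce the parameters of the classification. For a normalized indecomposable finite character $\chi$ of a group, let $\pi_\chi$ be its GNS representation. Let $M_\chi$ be the finite factor it generates, with tracial state $\tau_\chi$.

\begin{definition}\label{def:param}
In case (O) a \emph{parameter} is a pair $\mathbf p=(V,\chi)$, taken up to conjugation by $\Ga$. Here $V$ is an open self-commensurating subgroup of $G$, and $\chi$ is a normalized indecomposable finite character of $\Ga\cap V$. We put
$$\pi_{\mathbf p}=\Ind_{\Ga\cap V}^{\Ga}\pi_\chi,\qquad M_{\mathbf p}=B(\ell^2(G/V))\otimes M_\chi.$$
In case (C) a \emph{parameter} is a pair $\mathbf p=(K,\chi)$. Here $K$ is an irreducible continuous representation of $G$, taken up to equivalence, and $\chi$ is a normalized indecomposable finite character of $\Ga$. We put
$$\pi_{\mathbf p}=K\otimes\pi_\chi,\qquad M_{\mathbf p}=B(K)\otimes M_\chi.$$
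In both cases $\pi_{\mathbf p}(\Ga)\subset M_{\mathbf p}$, and we define $\varphi_{\mathbf p}=(\Tr\otimes\tau_\chi)\circ\pi_{\mathbf p}$ on the positive cone of $\A$. The parameter is \emph{reduced} if $\pi_{\mathbf p}(\Ga)''=M_{\mathbf p}$.
\end{definition}

Not every parameter is reduced. For instance, inducing the regular representation of $\Ga\cap V$ gives the regular representation of $\Ga$.

\begin{theorem}\label{thm:char}
\phantom{}
\begin{enumerate}
\item For every parameter $\mathbf p$, the representation $\pi_{\mathbf p}$ is a stable factor representation.
\item Every stable factor representation of $\Ga$ is quasi-equivalent to $\pi_{\mathbf p}$ for a unique reduced parameter $\mathbf p$. In particular, it is not of type III.
\item Up to positive multiples, the indecomposable characters of $\Ga$ are exactly those $\varphi_{\mathbf p}$ that take at least one finite positive value. Distinct parameters give non-proportional characters. The character is finite if and only if $V=G$, respectively $K$ is trivial.
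\end{enumerate}
\end{theorem}

For the proof we need one more lemma.

\begin{lemma}\label{lem:irr}
The representation of $\Ga\times\Ga$ on $L^2(M_{\mathbf p})$ by left and right multiplication is irreducible. Its restriction to the diagonal subgroup is tame.
\end{lemma}

\begin{proof}
\textit{Case (O).} We have $L^2(M_{\mathbf p})=\ell^2(G/V\times G/V)\otimes L^2(M_\chi)$. The vector $\xi=\delta_{(V,V)}\otimes1$ is cyclic, and it is fixed by the diagonal copy of $\Ga\cap V$. This gives tameness. By Observation \ref{obs:selfcomm}, any vector fixed by this subgroup is supported at $(V,V)$. Since $M_\chi$ is a factor, such a vector is proportional to $\xi$. So the representation is irreducible.

\textit{Case (C).} We have $L^2(M_{\mathbf p})=K\otimes\overline K\otimes L^2(M_\chi)$. The diagonal action on the last factor is tame, since the vectors $\pi_\chi(\ga)$ span a dense subspace. Its only invariant vectors are the scalars.

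Let $K$ lie in the $k$-th tensor power. For the diagonal representation, the eigenspace of $U_t$ with eigenvalue $t^{2k}$ is then $\mathcal B=K\otimes\overline K\otimes1$. Hence an operator $T$ commuting with $\Ga\times\Ga$ preserves $\mathcal B$. The compression of $(g,h)$ to $\mathcal B$ equals $\chi(gh^{-1})\,K(g)\otimes\overline K(h)$, and $\chi$ does not vanish near the identity of $G(n)$. So $T|_{\mathcal B}$ commutes with the identity components of all the groups $G(n)\times G(n)$. Their union is dense in $G\times G$, so $T|_{\mathcal B}$ is scalar. As $\mathcal B$ is cyclic, $T$ is scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
The center of $\pi_{\mathbf p}(\Ga)''$ commutes with the representation of Lemma \ref{lem:irr}, so it is trivial. The diagonal representation extends to $G$ and normalizes $\pi_{\mathbf p}(\Ga)''$. This proves the first part.

Let $\pi$ be a stable factor representation. The action $\al$ of $G$ on $M=\pi(\Ga)''$ is ergodic, because $M^G$ is the center of $M$.

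In case (O), ergodicity implies that the set $X$ of Theorem \ref{thm:impr} is a single orbit $G/V$. The dense subgroup $\Ga$ is transitive on it, and $\pi(\ga)p_x\pi(\ga)^*=p_{\ga x}$. Let $p$ be the projection attached to the coset $V$, and let $\pi_0$ be the representation of $\Ga\cap V$ on its range. Then $\pi=\Ind\pi_0$ and $M\cong B(\ell^2(G/V))\otimes N$, where $N=pMp$. Each operator $p\pi(\ga)p$ equals $\pi_0(\ga)$ or $0$, so $\pi_0$ generates $N$.

In case (C), Corollary \ref{cor:class} gives $M\cong B(K)\otimes N$. The automorphisms $\Ad\pi(\ga)$ and $\Ad K(\ga)$ agree on $B(K)$. Hence $\pi=K\otimes\pi_0$, where the representation $\pi_0$ generates $N$.

In both cases the factor $N$ has a faithful normal state invariant under $\Ad\pi_0$. This state is a trace, so $\pi_0$ is quasi-equivalent to some $\pi_\chi$. We have found a reduced parameter.

Next we show that a reduced parameter can be read off from $\pi_{\mathbf p}$. In case (O), the diagonal projections of $B(\ell^2(G/V))$ form a family as in Theorem \ref{thm:impr}. By \eqref{eq:zA}, $z(A)\ne0$ exactly when $A\preceq gVg^{-1}$ for some $g$. Together with Observation \ref{obs:selfcomm}, this determines $V$ up to conjugacy and gives $p=z(V)$. Then $\chi$ is the normalized trace of $p\,\pi_{\mathbf p}(\cdot)\,p$. In case (C), the representation $u=K\otimes1$ satisfies both conditions of Theorem \ref{thm:split}. So $u$ is determined by $\pi_{\mathbf p}$, and so is $u^*\pi_{\mathbf p}=1\otimes\pi_\chi$. This proves the second part.

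By Lemma \ref{lem:stable} and the second part, every indecomposable character is proportional to $\varphi_{\mathbf p}$ for a unique reduced $\mathbf p$. Conversely, suppose that $\varphi_{\mathbf p}$ takes a finite positive value. Then $\Tr\otimes\tau_\chi$ is semifinite on the factor $M=\pi_{\mathbf p}(\Ga)''$. The subspace $L^2(M)\subset L^2(M_{\mathbf p})$ is nonzero and invariant under $\Ga\times\Ga$, so it is the whole space by Lemma \ref{lem:irr}. Hence the trace-preserving conditional expectation onto $M$ is the identity. Thus $\mathbf p$ is reduced and $\varphi_{\mathbf p}$ is a character.

Finally, a proper self-commensurating subgroup has infinite index, and a nontrivial $K$ is infinite-dimensional. This gives the last claim.
\end{proof}

\subsection{Examples}
Below we use the conventions $\infty^0=1$ and $0\cdot\infty=0$.

\begin{example}
Let $\Ga=S(\infty)$. The open self-commensurating subgroups of $\Sym(\N)$ are the setwise stabilizers of finite sets. So a parameter consists of a Young diagram $\la$ and a point $\omega$ of the Thoma simplex. Up to a constant factor, the corresponding function on the Young graph is
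$$\varphi(\nu)=\sum_{\kappa\subset\la}\infty^{|\la/\kappa|}\,s_{\nu/\kappa}(\omega).$$
Here the term with $|\kappa|=k$ collects the cosets in which exactly $k$ of the $|\la|$ marked points lie in $\{1,\ldots,|\nu|\}$. The diagram $\la$ is the flange of \cite{VK85,Was81}.
\end{example}

\begin{example}
Let $\Ga=U(\infty)$. Then $K=S_\la(H)\otimes S_\mu(\overline H)$ for two Young diagrams $\la,\mu$. The character $\chi$ has the form $\prod_if(x_i)$, where the $x_i$ are the eigenvalues and $f$ is an Edrei--Voiculescu function \cite{Voi76}. Restricting $K$ to $U(n)$, we find the function on the Gelfand--Tsetlin graph. Its value at a signature $\nu$ of length $n$ is the coefficient of the irreducible character $\chi_\nu$ in
$$\sum_{\kappa\subset\la,\ \rho\subset\mu}\infty^{|\la/\kappa|+|\mu/\rho|}\;s_\kappa(x)\,s_\rho(x^{-1})\prod_{i=1}^nf(x_i).$$
\end{example}

\subsection{The group $GL(\infty,\F_q)$}

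Let $G$ be the group of infinite matrices over $\F_q$ that are invertible and, together with their inverses, have finitely many nonzero entries in each row and column. It acts on the spaces spanned by two dual bases $e_i$ and $e_i^*$. The orbit of a finite tuple is determined by its linear relations and pairings, so $G$ is oligomorphic. The group $\Ga=GL(\infty,\F_q)$ is a dense normal subgroup.

We take for $G_n$ the subgroup fixing $e_i$ and $e_i^*$ for $i\le n$. Then $\Ga_n=GL(n,\F_q)$. The group $G_n\cong G$ contains a dense copy of the infinite simple group $SL(\infty,\F_q)$. So it has no proper open subgroups of finite index.

\begin{proposition}\label{prop:GL}
Every indecomposable character of $GL(\infty,\F_q)$ is finite. Thus the list of Skudlarek \cite{Sku76} exhausts the traceable factor representations of this group.
\end{proposition}

\begin{proof}
Suppose that $\pi=\pi_{\mathbf p}$ is traceable, with $\mathbf p=(V,\chi)$ reduced and $V\neq G$. By Lemma \ref{lem:stable} there is a nonzero projection $e\in\pi(\Ga_n)''$ of finite trace. It is $G_n$-invariant, so by \eqref{eq:zA}
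\begin{equation}\label{eq:e}
e\le z(G_n)=\sum_{x\in X_n}p_x,
\end{equation}
where $X_n$ is the set of fixed points of $G_n$ in $G/V$.

Let $W$ be the span of $e_1,\ldots,e_n$ and $W'$ the span of the remaining $e_i$. For a linear map $f\colon W\to W'$, extended by zero on $W'$, put $t_f=1+f\in\Ga$.

Assume that $x\in X_n$ and $t_fx\in X_n$ for some injective $f$. Then $G_x$ contains $t_f^{-1}ht_fh^{-1}=t_{hf-f}$ for all $h\in G_n$. The map $hf$ runs over all injective maps, and every map is a difference of two injective ones. So $G_x$ contains every $t_{f'}$. Together with $G_n$, these elements generate the pointwise stabilizer of $e_1^*,\ldots,e_n^*$.

If the same happened for the transposed matrices $t_f^{T}$ at some point $y\in X_n$, then $G_y$ would contain the pointwise stabilizer of $e_1,\ldots,e_n$. We have $y=\ga x$ for some $\ga\in\Ga_m$ with $m\geq n$. So $G_x$ would contain the pointwise stabilizers of $e_1,\ldots,e_m$ and of $e_1^*,\ldots,e_m^*$. These generate a dense subgroup, which contradicts $V\neq G$.

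Hence, after applying the automorphism $g\mapsto(g^T)^{-1}$ if necessary, we have $t_fX_n\cap X_n=\varnothing$ for every injective $f$. By \eqref{eq:e},
\begin{equation}\label{eq:zero}
e\,\pi(t_f)\,e=0\qquad\text{for every injective }f.
\end{equation}

Fix a subspace $L\subset W'$ of dimension $2n$. The elements $t_f$ with $f(W)\subset L$ form a finite abelian group. Its characters are $t_f\mapsto\varepsilon(\operatorname{tr}(bf))$, where $b\colon L\to W$ is linear and $\varepsilon$ is a fixed nontrivial additive character of $\F_q$. For a subspace $Y\subset L$, let $r_Y$ be the spectral projection corresponding to the characters with $\ker b=Y$.

Conjugation by $\Ga_n$ preserves $\ker b$, so $r_Y$ commutes with $e$. Choose $Y$ with $er_Y\ne0$. Since $\dim Y\ge n$, there is an injective $f$ with image in $Y$, and for it $\pi(t_f)r_Y=r_Y$. Then $e\,\pi(t_f)\,e\,r_Y=er_Y\neq0$, contrary to \eqref{eq:zero}.
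\end{proof}

\end{document}
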